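\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\Ind}{\mathsf{Ind}}
\DeclareMathOperator{\cd}{\mathsf{cd}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\dlim}[1]{\varprojlim\nolimits^{#1}}
\newcommand{\newterm}[1]{\emph{#1}}

\title[Holt's vanishing conjecture]{The cohomology of locally finite groups and Holt's vanishing conjecture}
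\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a locally finite group of cardinality at least $\aleph_n$. We prove in ZFC that $H^i(G,AG)=0$ for all $i\leq n$ and every abelian group $A$. This settles the vanishing conjecture made by Holt in 1981, which for general locally finite groups was known in degrees $0$ and $1$. The same induction shows that, for a regular cardinal $\kappa$, the cohomology of a locally finite group of cardinality at least $\kappa^{+n}$ vanishes up to degree $n$ on all modules induced from subgroups of cardinality less than $\kappa$.
\end{abstract}
\maketitle

\section{Introduction}

For a group $G$ and an abelian group $A$, the cohomology of $G$ with coefficients in the induced module $AG=\Z G\otimes_\Z A$ records how $G$ behaves at infinity. In degree zero it decides whether $G$ is finite, in degree one it counts the ends of $G$, and its concentration in a single degree is the characteristic feature of duality groups.

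Our subject is this cohomology for locally finite groups, where it is expected to be governed by cardinality alone. Let $G$ be locally finite of cardinality $\aleph_n$ with $n<\omega$, and let $k$ be a finite field whose characteristic is not the order of an element of $G$. Holt \cite{Hol81b} made three conjectures, which we list as in \cite{KT97}:
\begin{itemize}
\item[(H1)] the cohomological dimension $\cd_k G$ is $n+1$;
\item[(H2)] $H^{n+1}(G,kG)$ has cardinality $2^{\aleph_n}$;
\item[(H3)] $H^i(G,kG)=0$ for $0\leq i\leq n$.
\end{itemize}
The first two assert that certain cohomology classes exist. The third, which we call the vanishing conjecture, asks for every cocycle of low degree to be trivialised. Its version for arbitrary coefficients $AG$ and arbitrary cardinalities is part of \cite[Conjecture 1.2]{DKLT02}.

Kropholler and Thomas \cite{KT97} showed that (H1) is consistent with ZFC. Dicks, Kropholler, Leary and Thomas \cite{DKLT02} constructed an action of $G$ with finite stabilisers on a contractible CW-complex of dimension $n+1$, so that $H^i(G,AG)=0$ for $i>n+1$. As for (H3), the case $i=0$ is trivial, and the case $i=1$ is Holt's theorem that uncountable locally finite groups have one end \cite{Hol81a}. Its proof rests on a connectivity property of coset graphs; see \cite{AR26} for a recent account. In degrees $i\geq 2$, we know of no earlier vanishing theorem that covers all locally finite groups of some uncountable cardinality beyond $\aleph_{i-1}$. Our main result proves the vanishing conjecture in full.

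\begin{mainthm}\label{main-A}
Let $G$ be a locally finite group with $|G|\geq\aleph_n$, and let $A$ be an abelian group. Then $H^i(G,AG)=0$ for all $i\leq n$.

In particular, $H^*(G,AG)$ is concentrated in degree $n+1$ if $|G|=\aleph_n$, and it is zero if $|G|\geq\aleph_\omega$.
\end{mainthm}

The plan of the proof has a parallel in commutative algebra. Hrbek and Le~Gros \cite[Proposition 2.2 and \S3]{HLG23} study modules of projective dimension at most $n$ by an induction on $n$ with three moves. They find a countable multiplicative set whose inversion already makes the module projective, they enlarge the module so that it becomes divisible by this set, and they show that the remaining torsion is built from modules of projective dimension at most $n-1$ over quotient rings. For a locally finite group, the averaging idempotents of the finite subgroups of a subgroup $E$ take the place of a multiplicative set, with $\Q[G/E]$ as the localisation. We show that a single countably infinite subgroup $E$ trivialises any $n$-cocycle with values in $\Q G$, once the supports are saturated under $E$. The class then comes from degree $n-1$, with coefficients in the countably supported functions modulo the finitely supported ones (Remark~\ref{simplecase}). We therefore induct on the degree, for all cardinal bounds on supports at once.

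Two ingredients have no counterpart in \cite{HLG23}. The first is the counting argument of Lemma~\ref{filling}, which produces the trivialisation. It was suggested by Tamari's proof of the Ore condition \cite{Tam54}, by the uncertainty inequality for finite groups \cite{Mes92}, and by the rank arguments for $1$-cocycles of Peterson and Thom \cite{PT11}. The second is a gluing argument. For infinite supports, the subgroup $E$ may be larger than the induction can afford, and we recover one degree for each cardinal that is lost.

Since the induction treats all cardinal bounds together, it also applies to modules induced from infinite subgroups, such as permutation modules with small stabilisers.

\begin{mainthm}\label{main-B}
Let $\kappa$ be an infinite regular cardinal and $G$ a locally finite group with $|G|\geq\kappa^{+n}$. If $M$ is a direct sum of $G$-modules induced from subgroups of cardinality less than $\kappa$, then $H^i(G,M)=0$ for all $i\leq n$.
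\end{mainthm}

\section{Preliminaries}

We work in ZFC. Modules are left modules, and simplicial chains and homology have integer coefficients. Regular cardinals are assumed infinite, and $\kappa^{+s}$ is the $s$-th successor of $\kappa$, with $\kappa^{+0}=\kappa$. A set is \newterm{$\kappa$-small} if its cardinality is less than $\kappa$.

\subsection{}\label{ss:limits} We use the following standard properties of the derived limits $\dlim{p}$ of inverse systems of abelian groups over a directed set, see \cite[\S\S11--15]{Mar00}. They commute with products, they do not change on passing to a cofinal subset, and for $p>0$ they vanish on constant systems. For all $p\geq0$ they vanish on \newterm{pro-zero} systems, that is, systems in which every term receives a zero transition map.

Let $(C_\alpha)$ be an inverse system of non-negative cochain complexes such that $\dlim{p}C^j_\alpha=0$ for all $j$ and all $p>0$. Then there is a natural first quadrant spectral sequence
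\[
E_2^{p,j}=\dlim{p}H^j(C_\alpha)\Longrightarrow H^{p+j}(\varprojlim C_\alpha),
\]
whose edge map to $\varprojlim H^j(C_\alpha)$ is the canonical one.

\subsection*{Locally finite groups} For the rest of the paper, $G$ denotes a locally finite group.

\subsection{}\label{ss:ring} The \newterm{translation ring} $\Lambda$ of $G$ consists of the integer matrices $(a_{x,y})_{x,y\in G}$ for which there is a finite subgroup $F$ with $a_{x,y}=0$ unless $Fx=Fy$. For an abelian group $A$, it acts on the group $A^G$ of all functions $G\to A$, viewed as columns. We identify $g\in G$ with the matrix acting by $(gf)(x)=f(g^{-1}x)$. For $S\subseteq G$, let $\one_S$ be the corresponding diagonal idempotent, so that $g\one_Sg^{-1}=\one_{gS}$.

As a right $\Z G$-module, $\Lambda\cong\Z^G\otimes_\Z\Z G$. This module is flat because $\Z^G$ is torsion-free, and $\Lambda\otimes_{\Z G}\Z\cong\Z^G$. Hence for every $\Lambda$-module $M$ we have
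\begin{equation}\label{eq:ext}
H^j(G,M)\cong\Ext^j_\Lambda(\Z^G,M).
\end{equation}

\subsection{}\label{ss:supports} An element $v$ of a $\Lambda$-module $M$ is \newterm{supported on} $S$ if $\one_Sv=v$. If $v$ is supported on $S$ and on $S'$, then it is supported on $S\cap S'$. For a regular cardinal $\kappa$, the elements supported on $\kappa$-small sets form a submodule $\Gamma_\kappa(M)$, and we call $M$ \newterm{$\kappa$-supported} if $M=\Gamma_\kappa(M)$. This property passes to submodules, quotients and direct sums. For example, $AG=\Gamma_{\aleph_0}(A^G)$ is $\aleph_0$-supported.

\subsection{}\label{ss:cosets} Let $X$ be the simplicial complex whose vertices are the right cosets $Fx$ of the finite subgroups of $G$, and whose simplices are the finite chains of cosets under inclusion. A \newterm{$j$-flag} in a subgroup $K$ is a chain $\sigma=(F_0<\dots<F_j)$ of finite subgroups of $K$. Every $j$-simplex of $X$ has the form
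\[
\sigma y=(F_0y\subset\dots\subset F_jy)
\]
for a unique flag $\sigma$ in $G$ and a unique coset $F_0y$. The group $G$ acts on $X$ from the right, preserving $\sigma$.

We write $X(Fx)$ for the full subcomplex on the cosets contained in $Fx$. It is a finite cone. Its number of simplices does not depend on $x$ and is denoted by $n_F$.

\subsection{}\label{ss:resolution} A family $(c_x)_{x\in G}$ of $j$-chains of $X$ is \newterm{bounded by} a finite subgroup $F$ if each $c_x$ lies in $X(Fx)$. The families bounded by some $F$ form a $\Lambda$-module $P_j$, with $(ac)_x=\sum_ya_{x,y}c_y$. Each $X(Fx)$ is acyclic, so the boundary maps and the augmentation make $P$ a resolution of $\Z^G$.

We have $P_j=\bigoplus_\sigma P_\sigma$, where $\sigma$ runs over the $j$-flags and $P_\sigma$ consists of the families involving only simplices $\sigma y$. Put $u_\sigma=(\sigma x)_{x\in G}$, and let $T$ be a transversal of the right cosets of $F_0$. Then $a\mapsto au_\sigma$ is an isomorphism $\Lambda\one_T\to P_\sigma$, so $P$ is a projective resolution. The element $u_\sigma$ is fixed by $F_0$. For any $\Lambda$-module $M$, multiplication by $\one_T$ is a bijection $M^{F_0}\to\one_TM$, with inverse $w\mapsto\sum_{g\in F_0}gw$. Thus evaluation at $u_\sigma$ identifies $\Hom_\Lambda(P_\sigma,M)$ with $M^{F_0}$.

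\subsection{}\label{ss:functions} A \newterm{support function} $d$ assigns to each finite subgroup $F$ a subgroup $d(F)\geq F$, in an order-preserving way. It is $\kappa$-small if all its values are, and we compare support functions pointwise. For a subgroup $E$, the \newterm{$E$-saturation} of $d$ is the support function
\[
d^E(F)=\bigcup\{d(\langle F,E'\rangle)\mid E'\leq E\text{ finite}\}.
\]
We say that $d$ is \newterm{$E$-saturated} if $d^E=d$. The function $d^E$ is always $E$-saturated. If $\kappa$ is regular and both $d$ and $E$ are $\kappa$-small, then so is $d^E$.

Let $Y_d$ be the full subcomplex of $X$ on the cosets $Fx$ with $x\notin d(F)$. If $Fx\in Y_d$, then $X(Fx)\subseteq Y_d$. We abbreviate
\[
H_j(Fx;d)=H_j\big(X(Fx),X(Fx)\cap Y_d\big).
\]

\subsection{}\label{ss:cochains} For a subgroup $K$, let $P(K,d)$ be the complex $\bigoplus_{\sigma\text{ in }K}P_\sigma$ modulo the subcomplex of families of chains lying in $Y_d$. The part of this subcomplex in $P_\sigma$ is generated by $\one_{G\setminus d(F_j)}u_\sigma$. Therefore
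\[
C^j_d(K,M):=\Hom_\Lambda(P_j(K,d),M)=\prod_{(F_0<\dots<F_j)\text{ in }K}\one_{d(F_j)}M^{F_0},
\]
and the coboundary $\delta$ is the alternating sum over the faces of a flag. We denote the cohomology of this complex by $H^j_d(K,M)$. For $K'\leq K$ and $d\leq d'$, restriction gives a map $H^j_d(K,M)\to H^j_{d'}(K',M)$. When $d$ is constant with value $G$ we drop the subscript. By \eqref{eq:ext}, the complex $C^*(G,M)$ computes the ordinary cohomology of $G$.

We close the section with three formal lemmas about these complexes.

\begin{lemma}\label{small}
Let $\kappa$ be regular, $M$ a $\Lambda$-module and $e$ a support function.
\begin{itemize}
\item[(i)] For every $K\leq G$, the group $C^j_e(K,\Gamma_\kappa(M))$ is the union of the groups $C^j_d(K,M)$ over the $\kappa$-small support functions $d\leq e$.
\item[(ii)] For every finite $F\leq G$, the map $H^j_e(F,\Gamma_\kappa(M))\to H^j_e(F,M)$ is injective.
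\end{itemize}
\end{lemma}
\begin{proof}
(i) One inclusion is clear. Given $\xi\in C^j_e(K,\Gamma_\kappa(M))$, choose for each $j$-flag $\sigma$ in $K$ a $\kappa$-small set $S_\sigma\subseteq e(F_j)$ supporting $\xi(\sigma)$. Let $d(F)$ be generated by $F$ and the finitely many sets $S_\sigma$ with $\sigma$ in $F\cap K$. This subgroup is $\kappa$-small, by local finiteness if $\kappa=\aleph_0$, and $\xi\in C^j_d(K,M)$.

(ii) Suppose that $\xi=\delta\beta$, where $\xi$ takes values in $\Gamma_\kappa(M)$. As $\xi$ has finitely many values, they are all supported on one $\kappa$-small set $S$ with $FS=S$. The idempotent $\one_S$ commutes with $F$ and with all diagonal matrices, so it acts on the complex $C_e^*(F,M)$. Hence $\xi=\delta(\one_S\beta)$.
\end{proof}

\begin{lemma}\label{transfer}
Let $K'\leq K$ be subgroups, $d\leq d'$ support functions, and $j\geq0$. Suppose that for every finite $F\leq K'$ there is a finite $L$ with $F\leq L\leq K$ such that $H_j(Fx;d')\to H_j(Lx;d)$ is zero for all $x\in G$. Then $H^j_d(K,I)\to H^j_{d'}(K',I)$ is zero for every injective $\Lambda$-module $I$.
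\end{lemma}
\begin{proof}
Since $\Hom_\Lambda(-,I)$ is exact, it is enough to show that $P(K',d')\to P(K,d)$ is zero on $H_j$. Represent a cycle by a family $(c_x)$ bounded by a finite subgroup $B$. Put $F=B\cap K'$, and take $L$ as in the hypothesis.

Each $c_x$ lies in the disjoint union of the complexes $X(Fy)$ with $Fy\subseteq Bx$, and its component in $X(Fy)$ is a cycle modulo $Y_{d'}$. Modulo $Y_d$, this component is the boundary of a chain in $X(Ly)$. Adding these chains for each $x$, we obtain a family which is bounded by $\langle B,L\rangle$ and involves only flags in $K$. Its boundary in $P(K,d)$ is the image of the given cycle.
\end{proof}

\begin{lemma}\label{gluing}
Let $M$ be a $\Lambda$-module and $e_0\leq e_1\leq\cdots$ support functions, and write $H^j_i(-)=H^j_{e_i}(-,M)$. Let $K$ be the union of a directed family $\Kcal$ of subgroups, and let $r\geq-1$ and $c\geq0$ be integers. Suppose that for all $i\geq0$, $j\leq r$ and $K'\in\Kcal$, there is $K''\in\Kcal$ containing $K'$ such that $H^j_i(K'')\to H^j_{i+c}(K')$ is zero. Then, for every $i$, the map
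\[
H^j_i(K)\to H^j_{i+(r+1)c}(K)
\]
is zero for $j\leq r$. For $j=r+1$, it kills each class whose restriction to every member of $\Kcal$ is zero.
\end{lemma}
\begin{proof}
The inverse system $(C^j_{e_i}(K',M))_{K'\in\Kcal}$ has limit $C^j_{e_i}(K,M)$. It is a product, indexed by flags, of systems which are constant on a cofinal subset. Its higher limits therefore vanish, and \S\ref{ss:limits} gives a spectral sequence for each $i$. Let $\Phi^0\supseteq\Phi^1\supseteq\dots\supseteq\Phi^{j+1}=0$ be the resulting filtration of $H^j_i(K)$. Here $\Phi^p/\Phi^{p+1}=E_\infty^{p,j-p}$, and $\Phi^1$ consists of the classes restricting to zero on all members of $\Kcal$.

For $j\leq r$, the morphism of inverse systems $H^j_i(-)\to H^j_{i+c}(-)$ has pro-zero image, so it is zero on all derived limits. Thus passing from $i$ to $i+c$ is zero on the rows $0,\dots,r$ of $E_2$, and hence of $E_\infty$. In total degree $j$, it sends $\Phi^p$ into $\Phi^{p+1}$ whenever $j-p\leq r$. Both claims follow by doing this $r+1$ times.
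\end{proof}

\section{Dominating subgroups and the trivialisation of cocycles}

This section shows that a cocycle becomes a coboundary when its supports are saturated under a subgroup which is large enough compared with them. Everything rests on the following statement about finite subgroups. Its hypothesis does not involve the orders of the groups $d'(F')$.

\begin{lemma}\label{filling}
Let $F$ and $E$ be subgroups of a finite subgroup $L\leq G$. Let $d\leq d'$ be support functions with $d(\langle F',E\rangle)\leq d'(F')$ for all $F'\leq F$. If
\[
|E|>4^{n_F}\,n_F\,|L\cap d(F)|,
\]
then $H_j(Fx;d')\to H_j(Lx;d)$ is zero for all $j\geq0$ and all $x\in G$.
\end{lemma}
\begin{proof}
If $x\notin d(F)$, then $X(Fx)\subseteq Y_d$ and the claim is clear, so assume $x\in d(F)$. Let $\ell$ be a $j$-chain in $X(Fx)$ whose boundary lies in $Y_{d'}$. The group $L^x=x^{-1}Lx$ acts on $X(Lx)$ from the right. Its subgroup $D=L^x\cap d(F)$ has order $|L\cap d(F)|$.

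We first construct a set $W\subseteq L^x$ with $|W|\geq4^{-n_F}|L|/|D|$ such that, for any two distinct $w,w'\in W$, the element $\gamma=w'w^{-1}$ satisfies
\begin{equation}\label{eq:good}
\ell\gamma\text{ lies in }Y_d\qquad\text{and}\qquad\partial\ell\,\gamma\text{ lies in }Y_{d'}.
\end{equation}
Let $F'y$ be a vertex of $X(Fx)\cap Y_{d'}$, and put $S=d'(F')$, so that $y\notin S$. Colour the right cosets of $S$ black or white, independently and uniformly at random. For every $w$, the cosets $Sw$ and $Syw$ are distinct. So with probability $1/4$, the first is black and the second is white. Consequently, any finite subset of $G$ has a subset, of at least a quarter of its size, in which $Syw'\neq Sw$ for all members $w,w'$. This inequality says that $F'y\,w'w^{-1}$ belongs to $Y_{d'}$.

Starting from $L^x$, apply this selection once for each of the at most $n_F$ vertices of $X(Fx)\cap Y_{d'}$. Then keep one element from each coset $Dw$ that is met. The resulting set $W$ has the required size and satisfies the second condition in \eqref{eq:good}. For distinct $w,w'\in W$ we have $\gamma\notin d(F)$, so $x\gamma\notin d(F)$ and $X(Fx\gamma)\subseteq Y_d$. This gives the first condition.

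Next, consider the order-preserving map $\varphi(F'y)=\langle F',E\rangle y$ on the vertices of $X(Lx)$. It commutes with the action of $L^x$. Since $v\subseteq\varphi(v)$ for every vertex $v$, the prism operator
\[
h(v_0,\dots,v_p)=\sum_{i=0}^p(-1)^i\big(v_0,\dots,v_i,\varphi(v_i),\dots,\varphi(v_p)\big)
\]
satisfies $\partial h+h\partial=\varphi_*-\mathrm{id}$, where simplices with a repeated vertex are zero. Let $\sigma$ be a flag in $F$ with largest term $F'$, and let $y\in Lx$. If $\sigma y$ lies in $Y_{d'}$, then $y\notin d(\langle F',E\rangle)$, and so $h(\sigma y)$ lies in $Y_d$. Moreover, $\varphi_*(\sigma y)$ depends only on $\sigma$ and the coset $Ey$.

It follows that the chains $\varphi_*(\ell w)$, $w\in W$, lie in a free abelian group of rank at most $n_F|L|/|E|$. By hypothesis, this number is smaller than $|W|$. Hence there is $\nu=\sum_{w\in W}\nu_ww$, with coprime integer coefficients, such that $\varphi_*(\ell\nu)=0$. Choose integers $b_w$ with $\sum_wb_w\nu_w=1$, and put
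\[
\mu=\sum_{w\in W}b_w\,\nu w^{-1}\in\Z L^x.
\]
Then $\varphi_*(\ell\mu)=0$, the identity has coefficient $1$ in $\mu$, and every other element $\gamma$ occurring in $\mu$ satisfies \eqref{eq:good}. Therefore $\ell-\ell\mu$ lies in $Y_d$. Also $\partial\ell\,\mu$ lies in $Y_{d'}$ and involves only flags in $F$, so $h(\partial\ell\,\mu)$ lies in $Y_d$. The identity
\[
\ell\mu=-\partial h(\ell\mu)-h(\partial\ell\,\mu)
\]
now shows that $\ell$ is a boundary in $X(Lx)$ modulo $Y_d$.
\end{proof}

To apply the lemma to infinite subgroups, we need to compare their sizes inside finite ones. Fix an ultrafilter $\Ucal$ on the set of finite subgroups of $G$ which contains $\{L\mid L\geq F\}$ for every finite $F$. It exists because $G$ is locally finite. For subgroups $D$ and $E$, write $D\prec E$ if
\[
\{L\mid |L\cap E|>N\,|L\cap D|\}\in\Ucal\quad\text{for every integer }N.
\]
This relation has the following properties.
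\begin{itemize}
\item[(O1)] If $D'\leq D\prec E\leq E'$, then $D'\prec E'$.
\item[(O2)] If $D$ has infinite index in $E$, then $D\prec E$.
\item[(O3)] If $D\prec E$ and $E'\not\prec E$, then $D\prec E'$.
\end{itemize}
The first is clear. For (O2), take $L$ containing more than $N$ elements of $E$ from distinct cosets of $D$. For (O3), since $\Ucal$ is an ultrafilter, there is $N_0$ with $|L\cap E|\leq N_0|L\cap E'|$ for all $L$ in a member of $\Ucal$.

Given a regular cardinal $\kappa$, we say that $E$ \newterm{dominates} a subgroup $H$ if $D\prec E$ for every $\kappa$-small subgroup $D\leq H$. The cardinal $\kappa$ will always be clear from the context.

\begin{lemma}\label{threshold}
Let $\kappa$ be regular, $n\geq1$ and $|G|\geq\kappa$. There are an integer $0\leq t\leq n$ and a subgroup $E_*$ with the following properties.
\begin{itemize}
\item[(i)] $E_*$ dominates $G$.
\item[(ii)] If $t>0$, then $\kappa$ is uncountable, and every subgroup of $G$ of cardinality less than $\kappa^{+t}$ is dominated by a $\kappa$-small subgroup of $E_*$.
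\item[(iii)] If $t<n$, then $|E_*|\leq\kappa^{+t}$.
\end{itemize}
\end{lemma}
\begin{proof}
If $\kappa=\aleph_0$, take $t=0$ and any countably infinite subgroup $E_*$.

Let $\kappa$ be uncountable. Every $\kappa$-small subgroup has infinite index in another $\kappa$-small subgroup, which dominates it by (O1) and (O2). So there is a largest $t\leq n$ such that every subgroup of cardinality less than $\kappa^{+t}$ is dominated by a $\kappa$-small subgroup of $G$. If $t=n$, take $E_*=G$.

If $t<n$, there is a subgroup $E_*$ with $|E_*|\leq\kappa^{+t}$ which is not dominated by any $\kappa$-small subgroup. Let $|H|<\kappa^{+t}$, and let $E$ be a $\kappa$-small subgroup dominating $H$. As $E$ does not dominate $E_*$, some $\kappa$-small $E'\leq E_*$ satisfies $E'\not\prec E$. By (O3), $E'$ dominates $H$. This proves (ii). Applied to $\kappa$-small $H$ and combined with (O1), it also proves (i).
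\end{proof}

\begin{prop}\label{restriction}
Let $\kappa$ be regular, $I$ an injective $\Lambda$-module, and $M=\Gamma_\kappa(I)$. Let $E_*$ be a subgroup, $e$ an $E_*$-saturated support function, and $K'\leq K$ subgroups. Assume one of the following.
\begin{itemize}
\item[(i)] $K'$ is finite and $E_*\cap K$ dominates $K$.
\item[(ii)] For some cardinal $\theta\geq\kappa$, we have $|K'|\leq\theta$, and every subgroup of $K$ of cardinality at most $\theta$ is dominated by a $\kappa$-small subgroup of $E_*\cap K$.
\end{itemize}
Then $H^j_e(K,M)\to H^j_e(K',M)$ is zero for all $j$.
\end{prop}
\begin{proof}
Let $\xi\in C^j_e(K,M)$ be a cocycle. By Lemma~\ref{small}(i), it belongs to $C^j_d(K,I)$ for a $\kappa$-small $d\leq e$. Let $H$ be the directed union of the subgroups $d(F)\cap K$, for $F\leq K'$ finite. In case (i), put $E=E_*\cap K$. In case (ii), we have $|H|\leq\theta$, and we take a $\kappa$-small $E\leq E_*\cap K$ dominating $H$. In both cases $E$ dominates $H$, and $d^E\leq e$ since $e$ is $E_*$-saturated.

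Let $F\leq K'$ be finite. Then $d(F)\cap K\prec E$, so there is a finite $L\geq F$ with
\[
|L\cap E|>4^{n_F}\,n_F\,|L\cap K\cap d(F)|.
\]
Since $F$ and $E$ lie in $K$, we may replace $L$ by $L\cap K$. By Lemma~\ref{filling}, applied to $F$, $L\cap E$ and $L$, the map $H_j(Fx;d^E)\to H_j(Lx;d)$ is zero for all $x$. By Lemma~\ref{transfer}, the restriction of $\xi$ to $K'$ is a coboundary in $C^*_{d^E}(K',I)$.

In case (ii), $d^E$ is $\kappa$-small, so this complex is contained in $C^*_e(K',M)$. In case (i), it is contained in $C^*_e(K',I)$, and we conclude by Lemma~\ref{small}(ii).
\end{proof}

\begin{rmk}\label{simplecase}
Suppose that a subgroup $E$ of cardinality at most $\kappa$ dominates $G$, as any countably infinite subgroup does for $\kappa=\aleph_0$. The second paragraph of the proof, with $K'=K=G$, shows that $H^n(G,\Gamma_\kappa(I))\to H^n(G,\Gamma_{\kappa^+}(I))$ is zero. Hence $H^n(G,\Gamma_\kappa(I))$ is a quotient of
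\[
H^{n-1}\big(G,\Gamma_{\kappa^+}(I)/\Gamma_\kappa(I)\big).
\]
This is the inductive step described in the Introduction, and it corresponds to $t=0$ in Lemma~\ref{threshold}. The argument of the next section handles all values of $t$.
\end{rmk}

\section{A vanishing theorem for modules with small supports}

We now carry out the induction and deduce Theorems~\ref{main-A} and~\ref{main-B}. The first step converts the inductive hypothesis into a statement about finite subgroups. This is why we work with all $\Lambda$-modules and not only with modules of functions.

\begin{lemma}\label{local}
Let $\kappa$ and $\lambda$ be regular cardinals, $q\geq0$, and $M=\Gamma_\kappa(I)$ for an injective $\Lambda$-module $I$. Suppose that $H^j(G,N)=0$ for all $j\leq q$ and all $\lambda$-supported modules $N$.

Then for every $\lambda$-small support function $e$, there is a $\lambda$-small support function $e'\geq e$ with the following property: every finite subgroup $F$ lies in a finite subgroup $F^+$ such that $H^j_e(F^+,M)\to H^j_{e'}(F,M)$ is zero for all $j\leq q$.
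\end{lemma}
\begin{proof}
The conclusion is preserved when $e'$ or $F^+$ is enlarged, so we may treat one degree $j\leq q$ at a time. Let $N$ be the cokernel of $P_{j+1}(G,e)\to P_j(G,e)$. If a family $(c_x)$ is bounded by $F$, then $c_x$ lies in $Y_e$ for all $x\notin e(F)$. Its class in $N$ is therefore supported on $e(F)$, and so $N$ is $\lambda$-supported.

The projection $\pi\colon P_j\to N$ is a cocycle. By hypothesis, $\pi=\beta\partial$ for some $\beta\colon P_{j-1}\to N$, where $P_{-1}=0$. By Lemma~\ref{small}(i), $\beta$ factors through $P_{j-1}(G,e')$ for a $\lambda$-small $e'$, which we may take to satisfy $e'\geq e$. Thus $\pi$ kills every bounded family of $j$-chains whose boundaries lie in $Y_{e'}$.

Fix $F$. For every $x$, the group $H_j(Fx;e')$ is generated by $n_F$ relative cycles, allowing zeros. Arrange these generators into $n_F$ families bounded by $F$. Each family is killed by $\pi$, so modulo $Y_e$ it is the boundary of a bounded family of $(j+1)$-chains. Let $F^+\geq F$ be a finite subgroup bounding all of these $n_F$ new families. Then $H_j(Fx;e')\to H_j(F^+x;e)$ is zero for all $x$, and hence so is $H_j(F'x;e')\to H_j(F^+x;e)$ for each $F'\leq F$.

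By Lemma~\ref{transfer}, the map $H^j_e(F^+,I)\to H^j_{e'}(F,I)$ is zero. By Lemma~\ref{small}(ii), the same holds with $M$ in place of $I$.
\end{proof}

\begin{theorem}\label{vanishing}
Let $\kappa$ be a regular cardinal and $n\geq0$. If $|G|\geq\kappa^{+n}$, then $H^n(G,M)=0$ for every $\kappa$-supported $\Lambda$-module $M$.
\end{theorem}
\begin{proof}
We induct on $n$, for all $\kappa$ simultaneously. For $n=0$, let $v\in M^G$ be supported on a $\kappa$-small set $S$. As $|G|\geq\kappa$, there is $g\notin SS^{-1}$. Then $v=gv$ is supported on $S\cap gS=\varnothing$, so $v=0$.

Let $n\geq1$, and assume the theorem in all smaller degrees. Embed $M$ in an injective $\Lambda$-module $I$. Then $M\subseteq\Gamma_\kappa(I)$, and $H^{n-1}(G,\Gamma_\kappa(I)/M)=0$ by induction. So $H^n(G,M)$ embeds in $H^n(G,\Gamma_\kappa(I))$, and we may assume that $M=\Gamma_\kappa(I)$. Fix a cocycle $\xi\in C^n(G,M)$. Take $t$ and $E_*$ from Lemma~\ref{threshold}, and put
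\[
\kappa_s=\kappa^{+s},\qquad q=n-t-1.
\]

\smallskip\noindent\emph{Step 1: the support functions.}
We construct $E_*$-saturated support functions $e_0\leq e_1\leq\cdots$ with $\xi\in C^n_{e_0}(G,M)$, and finite subgroups $F^{(i)}\geq F$ for each finite $F$ and each $i\geq0$. Writing $H^j_i(-)=H^j_{e_i}(-,M)$, we require that
\begin{equation}\label{eq:prozero}
H^j_i(F^{(i)})\to H^j_{i+1}(F)\quad\text{is zero for all }j\leq q.
\end{equation}
If $t=n$, the condition is empty, and we take $e_i$ constant with value $G$ and $F^{(i)}=F$.

If $t<n$, put $\lambda=\kappa_{t+1}$. Then $E_*$ is $\lambda$-small. For $j\leq q$ we have $j<n$ and $\lambda^{+j}\leq\kappa_n\leq|G|$, so the inductive hypothesis allows us to apply Lemma~\ref{local}. By Lemma~\ref{small}(i), $\xi\in C^n_d(G,M)$ for a $\kappa$-small $d$, and we put $e_0=d^{E_*}$. Given the $\lambda$-small function $e_i$, let $e_i'$ and $F^{(i)}=F^+$ be provided by Lemma~\ref{local}, and put $e_{i+1}=(e_i')^{E_*}$. This function is again $\lambda$-small.

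\smallskip\noindent\emph{Step 2: admissible subgroups.}
Call a subgroup $K$ \newterm{closed} if $F^{(i)}\leq K$ for all finite $F\leq K$ and all $i$. Every subset $S$ of $G$ lies in a closed subgroup of cardinality at most $|S|+\aleph_0$. We call $K$ \newterm{$0$-admissible} if it is closed, $|K|\leq\kappa$, and $E_*\cap K$ dominates $K$. For $1\leq s\leq t$, we call $K$ \newterm{$s$-admissible} if:
\begin{itemize}
\item $|K|\leq\kappa_s$, and $K$ is the union of a chain of $(s-1)$-admissible subgroups;
\item every subgroup of $K$ of cardinality at most $\kappa_{s-1}$ is dominated by a $\kappa$-small subgroup of $E_*\cap K$.
\end{itemize}

We claim that for $0\leq s\leq t$, every subset $S$ of cardinality at most $\kappa_s$ lies in an $s$-admissible subgroup. If $t=0$, then $|E_*|\leq\kappa$, and any closed subgroup of cardinality $\kappa$ containing $S$ and $E_*$ will do.

If $t>0$, then $\kappa$ is uncountable, and we use induction on $s$. We may assume that $S=\{g_\alpha\mid\alpha<\kappa_s\}$, with repetitions allowed. Choose recursively subgroups $K_\alpha$, $\alpha<\kappa_s$, which are closed and $\kappa$-small if $s=0$, and $(s-1)$-admissible if $s>0$. We ask that $K_\alpha$ contain $g_\alpha$, the union $K_{<\alpha}$ of its predecessors, and a $\kappa$-small subgroup of $E_*$ dominating $K_{<\alpha}$. This is possible by Lemma~\ref{threshold}(ii), as $|K_{<\alpha}|<\kappa_s\leq\kappa_t$. Let $K=\bigcup_\alpha K_\alpha$. Since $\kappa_s$ is regular, every subgroup of $K$ of cardinality less than $\kappa_s$ lies in some $K_{<\alpha}$. Hence $K$ is $s$-admissible, which proves the claim.

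\smallskip\noindent\emph{Step 3: one degree for each cardinal.}
Put $c_{-1}=1$ and $c_s=(q+s+1)c_{s-1}$. We show by induction on $0\leq s\leq t$ that for every $s$-admissible $K$,
\begin{equation}\label{eq:admissible}
H^j_i(K)\to H^j_{i+c_s}(K)\quad\text{is zero for all }i\geq0\text{ and }j\leq q+s+1.
\end{equation}

For $s=0$, let $\Kcal$ be the family of finite subgroups of $K$. Since $K$ is closed, \eqref{eq:prozero} is the hypothesis of Lemma~\ref{gluing} with $r=q$ and $c=1$. By Proposition~\ref{restriction}(i), every class in $H^{q+1}_i(K)$ restricts to zero on every member of $\Kcal$. Thus Lemma~\ref{gluing} gives \eqref{eq:admissible}.

For $s>0$, let $\Kcal$ be a chain of $(s-1)$-admissible subgroups with union $K$. The case $s-1$ of \eqref{eq:admissible} is the hypothesis of Lemma~\ref{gluing} with $r=q+s$, $c=c_{s-1}$ and $K''=K'$. By Proposition~\ref{restriction}(ii) with $\theta=\kappa_{s-1}$, every class in $H^{q+s+1}_i(K)$ restricts to zero on every member of $\Kcal$. Again Lemma~\ref{gluing} gives \eqref{eq:admissible}.

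\smallskip\noindent\emph{Step 4: conclusion.}
By Step 2, the $t$-admissible subgroups form a directed family with union $G$. Since $q+t+1=n$, the case $s=t$ of \eqref{eq:admissible} is the hypothesis of Lemma~\ref{gluing} for this family, with $r=n$ and $c=c_t$. Therefore $\xi$ is a coboundary in $C^*_{e_i}(G,M)$ for $i=(n+1)c_t$. This is a subcomplex of $C^*(G,M)$, so the class of $\xi$ in $H^n(G,M)$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-A}]
The module $AG$ is $\aleph_0$-supported by \S\ref{ss:supports}, so Theorem~\ref{vanishing} applies in each degree $i\leq n$. If $|G|=\aleph_n$, then $G$ acts with finite stabilisers on a contractible CW-complex of dimension $n+1$ by \cite{DKLT02}. As $AG$ has no higher cohomology over finite subgroups, this gives the vanishing in degrees above $n+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-B}]
Let $B$ be a $\kappa$-small subgroup and $N$ a $B$-module. The map $v\mapsto(b\mapsto b^{-1}v)$ embeds $N$ in the module $\mathsf{Map}(B,N)$ of all functions, on which $B$ acts by left translation. The induced module $\Ind_B^G\mathsf{Map}(B,N)$ consists of the functions $G\to N$ which vanish outside finitely many left cosets of $B$. It is therefore a $\kappa$-supported $\Lambda$-module.

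Induction and direct sums are exact. Hence each $M$ as in the statement fits into an exact sequence of $G$-modules $0\to M\to M'\to M''\to0$, where $M'$ is a $\kappa$-supported $\Lambda$-module and $M''$ is again as in the statement. By Theorem~\ref{vanishing}, $H^i(G,M')=0$ for $i\leq n$. So $H^0(G,M)=0$ and $H^i(G,M)\cong H^{i-1}(G,M'')$ for $1\leq i\leq n$, and the result follows by induction on $i$.
\end{proof}

\begin{rmk}
The range of degrees in Theorem~\ref{main-A} is optimal for every locally finite group $G$ of cardinality $\aleph_n$. Let $k$ be a field in which the orders of the elements of $G$ are invertible. The complex of \cite{DKLT02} gives $c=\cd_kG\leq n+1$. The functor $H^c(G,-)$ is right exact and non-zero on $kG$-modules, so it is non-zero on a free module, which has the form $AG$. Theorem~\ref{main-A} forces $c=n+1$. In particular, (H1) is a formal consequence of the theorem. The count in (H2) is not treated here.
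\end{rmk}

\begin{rmk}
Let $\widetilde G$ be any group with a locally finite normal subgroup $G$ of cardinality at least $\aleph_n$. As a $G$-module, $A\widetilde G$ has the form $A'G$ for an abelian group $A'$. Theorem~\ref{main-A} and the Lyndon--Hochschild--Serre spectral sequence then give $H^i(\widetilde G,A\widetilde G)=0$ for all $i\leq n$.
\end{rmk}

\begin{thebibliography}{DKLT02}

\bibitem[AR26]{AR26}
Hussain Al-Rasheed, \emph{A coarse-geometric interpretation of Holt's one-end theorem}, arXiv:2607.25846 (2026).

\bibitem[DKLT02]{DKLT02}
Warren Dicks, Peter~H. Kropholler, Ian~J. Leary, and Simon Thomas, \emph{Classifying spaces for proper actions of locally finite groups}, J. Group Theory \textbf{5} (2002), 453--480.

\bibitem[HLG23]{HLG23}
Michal Hrbek and Giovanna Le~Gros, \emph{The finite type of modules of bounded projective dimension and Serre's conditions}, arXiv preprint (November 2023).

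\bibitem[Hol81a]{Hol81a}
Derek~F. Holt, \emph{Uncountable locally finite groups have one end}, Bull. London Math. Soc. \textbf{13} (1981), 557--560.

\bibitem[Hol81b]{Hol81b}
Derek~F. Holt, \emph{The cohomological dimension of locally finite groups}, J. London Math. Soc. (2) \textbf{24} (1981), 129--134.

\bibitem[KT97]{KT97}
Peter~H. Kropholler and Simon Thomas, \emph{The consistency of Holt's conjectures on cohomological dimension of locally finite groups}, J. London Math. Soc. (2) \textbf{55} (1997), 76--86.

\bibitem[Mar00]{Mar00}
Sibe Marde\v{s}i\'c, \emph{Strong shape and homology}, Springer Monographs in Mathematics, Springer, Berlin, 2000.

\bibitem[Mes92]{Mes92}
Roy Meshulam, \emph{An uncertainty inequality for groups of order $pq$}, European J. Combin. \textbf{13} (1992), 401--407.

\bibitem[PT11]{PT11}
Jesse Peterson and Andreas Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011), 561--592.

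\bibitem[Tam54]{Tam54}
Dov Tamari, \emph{A refined classification of semi-groups leading to generalised polynomial rings with a generalised degree concept}, Proceedings of the International Congress of Mathematicians, Amsterdam, 1954.

\end{thebibliography}
\end{document}
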